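\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Op}{Op}

\title[Quantum unique ergodicity in high codimension]
{Quantum unique ergodicity for restrictions to submanifolds of high codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Hecke--Maass forms on a Hilbert modular variety of dimension $n$
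become equidistributed on a generic submanifold of dimension at least
$n/2+2\sqrt n$. The result is unconditional and has no exceptional
subsequence. It follows from a local estimate, uniform in the spectral
parameter: on a product of hyperbolic spaces, the mass of a joint
eigenfunction on such a submanifold is bounded and varies H\"older
continuously with the submanifold. For products of hyperbolic planes this
estimate fails on every submanifold of dimension less than $n/2$.
\end{abstract}

\maketitle

\section{Introduction}
\label{int}

Toth and Zelditch~\cite{t-z} showed that, when the geodesic flow is ergodic,
almost all eigenfunctions remain equidistributed after restriction to a
hypersurface which is not a mirror for the flow. Dyatlov and
Zworski~\cite{d-z} obtained a semiclassical version. They split the restricted
mass into diagonal terms, governed by equidistribution in the ambient
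manifold, and cross terms, which are small on average over the spectrum. The
averaging leaves an exceptional set of eigenfunctions, even if quantum unique
ergodicity is known. The method is also tied to codimension one, since a
typical geodesic misses any smaller submanifold.

In this paper we remove both limitations for arithmetic quotients of products
of hyperbolic spaces. We prove that the cross terms are small for each
eigenfunction individually, and we allow the codimension to be almost as
large as the rank.

Equidistribution of every Hecke--Maass form on thin subsets of the modular
surface was conjectured by Young~\cite{y}, who proved an analogue for
Eisenstein series. See Sun--Zhang~\cite{s-z} for results under the generalized
Lindel\"of hypothesis, and Ghosh--Reznikov--Sarnak~\cite{g-r-s} for
restriction bounds and their use in nodal geometry.
Christianson--Toth--Zelditch~\cite{c-t-z} have a theorem without exceptional
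set for the Cauchy data on a hypersurface, where the cross terms cancel. For
flat tori, see Bourgain--Rudnick~\cite{b-r} and Hezari--Rivi\`ere~\cite{h-r}.
Restrictions of higher rank Maass forms to homogeneous submanifolds were
estimated by Li--Young~\cite{l-y} and Marshall~\cite{m}.

Let
\[
X=\HH^{d_1}\times\dots\times\HH^{d_r},\qquad d_i\ge2,\qquad n=d_1+\dots+d_r,
\]
and let $\Delta_i$ be the Laplacian of the $i$th factor. A \emph{joint
eigenfunction} is a function $u\in C^\infty(X)$ with
\[
-\Delta_iu=E_iu,\qquad E_i\ge0,\qquad i=1,\dots,r .
\]
A \emph{flat plane} at $x$ is a subspace $\fa\subset T_xX$ spanned by $r$ unit
vectors, one tangent to each factor. These are the tangent spaces of the
maximal flats, that is, of the products of $r$ geodesics.

Now let $N\subset X$ be a smooth submanifold of codimension $k\ge1$, with
Riemannian measure $dS$. For $x\in N$, let $N_x^*\subset T_x^*X$ be the
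conormal space. For $\nu\in N_x^*$, let $\II_\nu$ be the second fundamental
form in the direction $\nu$. Thus, if $N=f^{-1}(0)$ locally, where $f$ is a
submersion into $\RR^k$, and $\nu=t\cdot df(x)$, then $\II_\nu$ is the
restriction of $\Hess(t\cdot f)$ to $T_xN$. The failure of a flat plane to be
transversal to $N$ is measured by
\[
e(\fa):=\dim\{\nu\in N_x^*:\ \nu|_{\fa}=0\}.
\]
We call $N$ \emph{admissible} if, for all $x\in N$, all
$\nu\in N_x^*\setminus0$ and all flat planes $\fa,\fa'$ at $x$,
\begin{equation}
\label{eq:adm}
\rank\,\II_\nu\big|_{(\fa\cap T_xN)\times(\fa'\cap T_xN)}\ >\ e(\fa)+e(\fa').
\end{equation}
When both planes are transversal to $N$, this says only that the bilinear form
does not vanish identically. The condition involves the $2$-jet of $N$ and
no dynamics. In Appendix~\ref{s:a} we show that admissible embeddings of a
compact manifold form an open and dense set in the $C^\infty$ topology,
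provided that
\begin{equation}
\label{eq:range}
k<r,\qquad (r-k)(r-k+1)\ \ge\ 6n-4r .
\end{equation}
For a product of hyperbolic planes, \eqref{eq:range} holds whenever
$\dim N\ge n/2+2\sqrt n$.

Our main result is the following.

\begin{theo}
\label{t:que}
Suppose that each $d_i$ is $2$ or $3$, and let $M=\Gamma\backslash X$, where
$\Gamma$ is a congruence lattice arising from a quaternion algebra over a
number field (the matrix algebra is allowed). Let $u_j$ be any sequence of
$L^2(M)$-normalized joint eigenfunctions of the $\Delta_i$ and of the Hecke
operators, with Laplace eigenvalues tending to infinity. Then for every
admissible $N\subset X$ and every $\psi\in C_{\rm c}(N)$,
\begin{equation}
\label{eq:quer}
\int_N\psi\,|u_j|^2\,dS\ \longrightarrow\ \frac1{\vol(M)}\int_N\psi\,dS,
\qquad j\to\infty .
\end{equation}
If the $u_j$ are real valued, then on any given nonempty open subset of $N$
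all but finitely many of them change sign.
\end{theo}

Arithmetic enters only through the theorem of Shem-Tov and
Silberman~\cite[Theorem~1]{s-s}, which extends the work of
Lindenstrauss~\cite{l}. It states that, for $M$ and $u_j$ as above,
\begin{equation}
\label{eq:que}
\int_M\chi\,|u_j|^2\,d\vol\ \longrightarrow\ \frac1{\vol(M)}\int_M\chi\,d\vol
\qquad\text{for all }\chi\in C_{\rm c}(M).
\end{equation}
The passage from \eqref{eq:que} to \eqref{eq:quer} is made by a local
estimate.

\begin{theo}
\label{t:loc}
Let $N$ be admissible and let $f$ be a defining submersion for $N$ near
$x_0\in N$. Put $\kappa=1/(8n+10)$. There is a neighbourhood $U$ of $x_0$ with
the following property. For $\psi\in C_{\rm c}^\infty(U)$ and any joint
eigenfunction $u$, the function
\[
F(s):=\int_X\delta(f(x)-s)\,\psi(x)\,|u(x)|^2\,d\vol(x),\qquad s\in\RR^k,
\]
satisfies
\begin{equation}
\label{eq:holder}
\|F\|_{C^\kappa(\RR^k)}\le C\,\|u\|^2_{L^2(B(x_0,2))},
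\end{equation}
where $C$ is independent of $u$ and of $E_1,\dots,E_r$.
\end{theo}

Using the theorem of Dyatlov and Jin~\cite{d-j} in place of \eqref{eq:que}, we
also obtain two-sided bounds without any arithmetic assumption.

\begin{theo}
\label{t:prod}
Let $M$ be a product of $r$ compact connected hyperbolic surfaces and let
$N\subset M$ be a compact admissible submanifold. There are $C,c>0$ such that
every normalized joint eigenfunction on $M$ satisfies $\|u\|_{L^2(N)}\le C$,
and satisfies $\|u\|_{L^2(N)}\ge c$ if $\min_iE_i\ge C$.
\end{theo}

\medskip\noindent
{\bf Remarks.}
(i) For a Laplace eigenfunction of frequency $\lambda$ on a general compact
manifold, and for $k\ge3$, the optimal bound for the $L^2$ norm of the
restriction is $C\lambda^{(k-1)/2}$; see Burq--G\'erard--Tzvetkov~\cite{b-g-t}.
Theorem~\ref{t:loc} replaces it by a constant for joint eigenfunctions. The
eigenvalues $E_i$ need not be of comparable size.

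\medskip\noindent
(ii) Suppose that $M=\Gamma\backslash X$ is compact and that $\Gamma$ preserves
the factors. Multiply the metrics of the factors by constants chosen outside a
countable union of hypersurfaces. Then every Laplace eigenfunction is a joint
eigenfunction, and admissibility is unaffected. For these metrics,
\eqref{eq:holder} holds for all eigenfunctions of the Laplacian.

\medskip\noindent
(iii) For factors of bounded dimension, the range \eqref{eq:range} is
$k\le r-\mathcal O(\sqrt r)$. This is asymptotically optimal for
Theorem~\ref{t:loc}. Appendix~\ref{s:b} shows that even boundedness fails for
every submanifold with $k>r$.

\medskip\noindent
(iv) Condition \eqref{eq:adm} forces $k<r$, and \eqref{eq:range} requires
$r\ge9$. Our results therefore say nothing in rank one, and in particular they
do not settle the conjectures of~\cite{y}.

\medskip

In Section~\ref{pr} we write a joint eigenfunction as a discrete sum of plane
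waves and prove a trace estimate near Lipschitz graphs. Section~\ref{dec}
contains the decorrelation estimate. Two plane waves interact on $N$ only
where the difference of their frequencies is conormal to $N$. Condition
\eqref{eq:adm} confines such points to a controlled number of thin Lipschitz
graphs transversal to the flats, and the trace estimate shows that these carry
little mass. The three theorems are deduced in Section~\ref{qer}.

The division into diagonal and cross terms follows \cite{t-z} and \cite{d-z}.
The principle that additional commuting operators, together with a generic
second order condition, improve restriction bounds appears in Toth's
work~\cite{t} on integrable systems. The induction on scales in
Lemma~\ref{l:trace} is modelled on Guth's proof~\cite{g} of the multilinear
Kakeya inequality.

\section{Plane wave preliminaries}
\label{pr}

Take $x_0$ as the origin of the ball model in each factor, and put
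$\Omega=B(x_0,1)$. We use geodesic normal coordinates on $\Omega$. Let
$\BB=\prod_i\mathbb S^{d_i-1}$, and let
\[
B_i(x_i,b_i)=\log\frac{1-|x_i|^2}{|x_i-b_i|^2}
\]
be the Busemann functions, written in the ball model. For $b\in\BB$, the unit
vectors $\nabla B_i(x_i,b_i)$ span a flat plane, which we call $\fa(x,b)$.

Given $\lambda\in[1,\infty)^r$, define
\[
\mathcal S_\lambda=\{\xi=(\lambda_1b_1,\dots,\lambda_rb_r):\ b\in\BB\}\subset\RR^n,
\qquad
\varphi_\xi(x)=\sum_i\lambda_iB_i(x_i,b_i).
\]
We call $b=b(\xi)$ the direction of $\xi$. From now on, all constants are
independent of $\lambda$.

\begin{lem}
\label{l:phase}
For $\xi,\xi'\in\mathcal S_\lambda$ and $x\in\Omega$, the function
$\Psi=\varphi_\xi-\varphi_{\xi'}$ satisfies
\begin{gather}
\label{eq:lip}
|d\Psi(x)|\ge c|\xi-\xi'|,\qquad |\partial^\alpha\Psi(x)|\le C_\alpha|\xi-\xi'|,\\
\label{eq:hess}
\Hess\Psi(x)=0\quad\text{on }\ \fa(x,b(\xi))\times\fa(x,b(\xi')).
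\end{gather}
If $x$ is within $\eta$ of $x_0$, and $b(\xi),b(\xi')$ are within $\eta$ of
$b_0\in\BB$, then in our coordinates
\begin{equation}
\label{eq:slow}
\big|\,d\Psi(x)|_{\fa(x_0,b_0)}\big|\le C\eta\,|\xi-\xi'|.
\end{equation}
\end{lem}

\begin{proof}
The function $B_i$ is smooth, and $b_i\mapsto g_i:=\nabla B_i(x_i,b_i)$ is a
diffeomorphism onto the unit sphere at $x_i$. This gives \eqref{eq:lip}, one
factor at a time. Differentiating $|\nabla B_i|^2=1$ shows that
$\fa(x,b(\xi))$ lies in the kernel of $\Hess\varphi_\xi(x)$, which gives
\eqref{eq:hess}. Finally, $\langle g_i-g_i',g_i\rangle=\frac12|g_i-g_i'|^2$.
This proves \eqref{eq:slow} with $\fa(x,b(\xi))$ in place of $\fa(x_0,b_0)$,
and these two planes are $\mathcal O(\eta)$ apart.
\end{proof}

Let $\Xi$ be a maximal $1$-separated subset of $\mathcal S_\lambda$. A
\emph{wave sum} is an expression
\[
v=\sum_{\xi\in\Xi}e^{i\varphi_\xi}a_\xi,\qquad\text{with norm}\quad
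\tn v^2:=\sum_\xi\|a_\xi\|_{C^J(\Omega)}^2 .
\]
Here $J$ is a sufficiently large integer, depending only on $n$.

\begin{lem}
\label{l:sum}
Let $u$ be a joint eigenfunction and put $\lambda_i=1+\sqrt{E_i}$. On
$\Omega$, $u$ equals a wave sum with $\tn u\le C\|u\|_{L^2(B(x_0,2))}$.
\end{lem}

\begin{proof}
We use the inversion, Plancherel and Paley--Wiener theorems for the Helgason
Fourier transform~\cite[Chapter~III]{h}. The plane waves are
\[
e_{\mu,b}(x)=\exp\sum_l\big(i\mu_l+\tfrac{d_l-1}2\big)B_l(x_l,b_l),
\qquad \mu\in[0,\infty)^r,\ b\in\BB,
\]
and the Plancherel density satisfies $P(\mu)\le C\prod_l(1+\mu_l)^{d_l-1}$.

Write $E_l=(d_l-1)^2/4+\sigma_l^2$, with $\sigma_l$ nonnegative or purely
imaginary. Then $|\sigma_l-\lambda_l|\le C$. Let $h$ be the square of the
Fourier transform of an even nonnegative test function with small support and
integral one. Then $h\ge0$ on $\RR\cup i\RR$ and $h(0)=1$. The function
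\[
\widehat K(\mu)=\prod_l\frac{h(\mu_l-\sigma_l)+h(\mu_l+\sigma_l)}{1+h(2\sigma_l)}
\]
is the spherical transform of a kernel $K$ supported in the unit ball. It is
$\mathcal O(\langle\mu-\lambda\rangle^{-\infty})$ on $[0,\infty)^r$, and
$\widehat K(\sigma)=1$. The mean value property gives $u*K=u$. Hence, with
$g=\mathbf 1_{B(x_0,2)}u$, we have on $\Omega$
\[
u=g*K=\iint\widetilde g(\mu,b)\,\widehat K(\mu)\,e_{\mu,b}\,P(\mu)\,db\,d\mu .
\]
Partition $\BB$ into Borel sets $\BB_\xi$, $\xi\in\Xi$, such that
$|(\lambda_lb_l)_l-\xi|\le1$ on $\BB_\xi$. Define $e^{i\varphi_\xi}a_\xi$ to be
the part of the integral with $b\in\BB_\xi$. For such $b$, \eqref{eq:lip} gives
$\|e^{-i\varphi_\xi}e_{\mu,b}\|_{C^J}\le C\langle\mu-\lambda\rangle^J$. Also
$|\BB_\xi|\le C\prod_l\lambda_l^{1-d_l}$, so that
$|\BB_\xi|P(\mu)\le C\langle\mu-\lambda\rangle^n$. By the Cauchy--Schwarz
inequality,
\[
\|a_\xi\|_{C^J}^2\le C\int\!\!\int_{\BB_\xi}|\widetilde g|^2P\,db\,d\mu .
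\]
We sum over $\xi$ and apply the Plancherel theorem.
\end{proof}

For $R$ a power of two, let $\mathcal Q(R)$ be the family of dyadic cubes in
$\RR^n$ of side $R$. For a cube $\tau$ we write $v_\tau$ for the part of $v$
with $\xi\in\tau$. When this part is nonzero, we fix one of its frequencies
$\xi_\tau$ and put $\varphi_\tau=\varphi_{\xi_\tau}$.

By \eqref{eq:slow}, the modulus of a wave sum with directions in a small cap
varies slowly along the corresponding flats. The next lemma turns this into a
bound for the mass near a transversal Lipschitz graph. We split the
coordinates as $x=(y,z)\in\RR^q\times\RR^{n-q}$.

\begin{lem}
\label{l:trace}
For every $A>0$ there is $\eta_0>0$ with the following property. Let $v$ be a
wave sum whose amplitudes are compactly supported in an open set
$U\subset\Omega$, and whose frequencies satisfy
\begin{equation}
\label{eq:speed}
|\partial_y(\varphi_\xi-\varphi_{\xi'})|\le\eta_0|\xi-\xi'|\quad\text{on }U .
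\end{equation}
Let $\gamma:\RR^{n-q}\to\RR^q$ be $A$-Lipschitz and put
$W_\ell=(1+|y-\gamma(z)|/\ell)^{-2n}$. Then for all dyadic $\ell\le1$,
\[
I(\ell):=\sum_{\tau\in\mathcal Q(1/\ell)}\int W_\ell\,|v_\tau|^2\,dx
\le C_A\,\ell^{\,q-1/4}\sum_\xi\|a_\xi\|^2_{C^{3n}}.
\]
\end{lem}

\begin{proof}
Normalize the last sum to be $1$. Let $L$ be a large power of two and take
$\eta_0=1/L$. We claim that
\begin{equation}
\label{eq:step}
I(\ell/L)\le C_0L^{-q}I(\ell)+C_L\ell^n,
\end{equation}
where $C_0$ depends on $A$ but not on $L$. Granting this, choose $L$ with
$2C_0\le L^{1/4}$. Then $\widetilde I(\ell)=\ell^{1/4-q}I(\ell)$ satisfies
$\widetilde I(\ell/L)\le\frac12\widetilde I(\ell)+C_L'$. It is trivially bounded
for $1/L<\ell\le1$, hence bounded for all $\ell$.

To prove \eqref{eq:step}, we first linearize the phases. Take a partition of
unity $\sum_D\chi_D^2=1$, where $\chi_D$ is supported in a ball $D$ of radius
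$\ell^{1/2}$ and $\partial^\alpha\chi_D=\mathcal O(\ell^{-|\alpha|/2})$. Fix a
ball $D$ meeting $U$, a point $x_D\in D\cap U$, and a cube
$\pi\in\mathcal Q(L/\ell)$. For the frequencies $\xi\in\pi$, put
$\zeta_\xi=d(\varphi_\xi-\varphi_\pi)(x_D)$ and write
\[
\chi_D\,e^{i(\varphi_\xi-\varphi_\pi)}a_\xi=e^{i\zeta_\xi\cdot x}g_\xi .
\]
By \eqref{eq:lip},
$|\partial^\alpha g_\xi|\le C_L\ell^{-|\alpha|/2}\|a_\xi\|_{C^{3n}}$ for
$|\alpha|\le3n$. Let $\tilde g_\xi$ be obtained by cutting off the Fourier
transform of $g_\xi$ to the ball of radius $1/\ell$. Then
$\|g_\xi-\tilde g_\xi\|^2_{L^2}\le C_L\ell^{3n}\|a_\xi\|^2_{C^{3n}}$. There are
$\mathcal O(\ell^{-n/2})$ balls, and $\mathcal O_L(\ell^{-n})$ frequencies in
each $\pi$. So the squared errors add up to $\mathcal O_L(\ell^n)$, and it
suffices to show that
\begin{equation}
\label{eq:step2}
\int W_{\ell/L}\Big|\sum_{\tau\subset\pi}G_\tau\Big|^2
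\le CL^{-q}\sum_{\tau\subset\pi}\int W_\ell\,|G_\tau|^2,\qquad
G_\tau:=\sum_{\xi\in\tau}e^{i\zeta_\xi\cdot x}\tilde g_\xi ,
\end{equation}
where $\tau\in\mathcal Q(1/\ell)$ and $C$ is independent of $L$.

By \eqref{eq:speed} and \eqref{eq:lip}, the function $G=\sum G_\tau$ has
frequencies $\mathcal O(1/\ell)$ in $y$ and $\mathcal O(L/\ell)$ in $z$.
Therefore $|G|^2\le C|G|^2*|\vartheta|$, where
\[
\vartheta(y,z)=\ell^{-q}(L/\ell)^{n-q}\,\vartheta_0(y/\ell,Lz/\ell)
\]
and $\vartheta_0$ is a fixed even Schwartz function. A shift of $z$ by $z'$
changes $W_{\ell/L}$ by at most a factor $(1+AL|z'|/\ell)^{2n}$. Writing
$w=y-\gamma(z)$, we obtain
\[
W_{\ell/L}*|\vartheta|\le C\int_{\RR^q}\Big(1+\frac{L|w+y'|}{\ell}\Big)^{-2n}
\Big(1+\frac{|y'|}\ell\Big)^{-2n}\frac{dy'}{\ell^q}\le CL^{-q}W_\ell .
\]
For the last inequality, bound the first factor pointwise where $|w|\ge\ell$
and $|y'|\le|w|/2$, and bound the second factor pointwise elsewhere. Thus the
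left side of \eqref{eq:step2} is at most $CL^{-q}\int W_\ell|G|^2$.

We have $W_\ell(x+x')\le C(1+|x'|/\ell)^{2n}W_\ell(x)$. Hence $W_\ell$ is
comparable to its convolution $\widetilde W$ with a nonnegative Schwartz
mollifier at scale $\ell$ whose Fourier transform is supported in the ball of
radius $1/\ell$. By the lower bound in \eqref{eq:lip},
$\int\widetilde WG_\tau\overline{G_{\tau'}}=0$ unless $\tau$ and $\tau'$ are
within $C/\ell$ of each other. Each $\tau$ has boundedly many such neighbours,
and \eqref{eq:step2} follows.
\end{proof}

\section{Decorrelation of distant frequencies}
\label{dec}

Let $N$, $f$, $x_0$ be as in Theorem~\ref{t:loc}, and put $N_s=f^{-1}(s)$. We
sort pairs of frequencies by their distance, using a Whitney decomposition.
Say that two cubes touch if their closures meet. For $T$ a power of two, let
$\mathcal P_T$ be the set of $(\xi,\xi')\in\Xi^2$ whose cubes in
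$\mathcal Q(T)$ do not touch but whose cubes in $\mathcal Q(2T)$ do. These sets
are disjoint, and $T\le|\xi-\xi'|\le CT$ on $\mathcal P_T$. For a wave sum $v$,
define
\[
F_T(s)=\sum_{(\xi,\xi')\in\mathcal P_T}\int\delta(f-s)\,\psi\,
e^{i(\varphi_\xi-\varphi_{\xi'})}a_\xi\overline{a_{\xi'}}\,d\vol .
\]

\begin{prop}
\label{p:dec}
There are a neighbourhood $U$ of $x_0$ and a number $T_0$ such that, for
$\psi\in C_{\rm c}^\infty(U)$, all $s$, all $T\ge T_0$ and all wave sums $v$,
\[
|F_T(s)|\le C\,T^{-1/4}\,\tn v^2 .
\]
\end{prop}

\begin{proof}
After multiplying by a cutoff equal to one on $\supp\psi$, we may assume that
the amplitudes are compactly supported in $U$. Put
\[
\epsilon=\frac1{24n},\qquad\rho=T^{-1/2+\epsilon},
\]
and let $\ell$ be the dyadic number with $\frac12T^{-1/2}<\ell\le T^{-1/2}$. For
$T\ge4$, the set $\mathcal P_T$ is a union of products
$(\tau\cap\Xi)\times(\tau'\cap\Xi)$ with $\tau,\tau'\in\mathcal Q(1/\ell)$. Each
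cube occurs in $\mathcal O(T^{n/2})$ of these pairs. We write
\[
\Psi_{\tau\tau'}=T^{-1}(\varphi_\tau-\varphi_{\tau'}).
\]
By \eqref{eq:lip}, these functions are bounded in $C^\infty$ and satisfy
$c\le|d\Psi_{\tau\tau'}|\le C$.

\medskip\noindent
\emph{Step 1: localization.}
Fix $b,b'\in\BB$ and $\nu\in T_{x_0}^*X$ with $c\le|\nu|\le C$. We will find
$\eta>0$, depending on this triple, for which the following holds. Suppose that
$U\subset B(x_0,\eta)$, and that $v$, $v'$ are wave sums with directions within
$\eta$ of $b$, $b'$ respectively. Let $\mathcal R$ be any set of pairs
$(\tau,\tau')$ as above for which $|d\Psi_{\tau\tau'}(x_0)-\nu|\le\eta$, where
$\xi_\tau$ is a frequency of $v$ and $\xi_{\tau'}$ is a frequency of $v'$. Then
for large $T$,
\begin{equation}
\label{eq:local}
\sum_{(\tau,\tau')\in\mathcal R}\Big|\int\delta(f-s)\,\psi\,v_\tau
\overline{v'_{\tau'}}\,d\vol\Big|\le CT^{-1/4}\,\tn v\,\tn{v'}.
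\end{equation}

This implies the proposition. Indeed, the triples form a compact set, so
finitely many of these neighbourhoods cover it. Partition $\BB$ and the annulus
$\{c\le|\nu|\le C\}$ into pieces much smaller than a Lebesgue number of the
cover. Split $v$, and then the set of pairs, accordingly. This bounds $|F_T|$
by a fixed number of sums of the form \eqref{eq:local}.

In what follows $T$ is so large that $\rho\le\eta$.

\medskip\noindent
\emph{Step 2: stationary points.}
Let
\[
Z_{\tau\tau'}=\{x\in N_s\cap U:\ |d\Psi_{\tau\tau'}(x)|_{T_xN_s}|\le\rho\}.
\]
Write $v_\tau=e^{i\varphi_\tau}w_\tau$. A cube contains $\mathcal O(T^{n/2})$
frequencies, so \eqref{eq:lip} gives
\[
|\partial^\alpha w_\tau|\le CT^{n/4+|\alpha|/2}\,\tn{v_\tau},\qquad|\alpha|\le J.
\]
The same holds for $v'_{\tau'}$. Each integral in \eqref{eq:local} is an
oscillatory integral over $N_s$ with phase $T\Psi_{\tau\tau'}$. Insert a smooth
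cutoff in the variable $\rho^{-1}d\Psi_{\tau\tau'}|_{TN_s}$, supported in the
unit ball and equal to one in the ball of radius $1/2$. In the complementary
part, the tangential gradient of the phase is at least $T\rho/2$, and each
derivative of the amplitude or the cutoff costs at most $CT^{1/2}$. Each
integration by parts therefore gains $T^{-\epsilon}$. Since $J$ is large, these
parts contribute $\mathcal O(T^{-1})\tn v\,\tn{v'}$ in total. By the
Cauchy--Schwarz inequality, the rest is at most
\[
C\Big(\sum_{\mathcal R}\int_{Z_{\tau\tau'}}|v_\tau|^2\,dS\Big)^{1/2}
\Big(\sum_{\mathcal R}\int_{Z_{\tau\tau'}}|v'_{\tau'}|^2\,dS\Big)^{1/2}.
\]
Condition \eqref{eq:adm} is symmetric in the two planes, so it is enough to
prove that for each fixed $\tau$
\begin{equation}
\label{eq:goal}
\sum_{\tau':\,(\tau,\tau')\in\mathcal R}\ \int_{Z_{\tau\tau'}}|v_\tau|^2\,dS
\le CT^{-1/4}\,\tn{v_\tau}^2 .
\end{equation}

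If $\nu\notin N_{x_0}^*$, then the sets $Z_{\tau\tau'}$ are empty for small
$\eta$. Assume therefore that $\nu=t_0\cdot df(x_0)$, and put
\[
\fa=\fa(x_0,b),\quad\fa'=\fa(x_0,b'),\quad e=e(\fa),\quad e'=e(\fa').
\]
Let $p$ be the rank on the left side of \eqref{eq:adm}, so that $p-e-e'\ge1$.
Put $V=\fa'\cap T_{x_0}N$. The linear map
\[
\Lambda_0:\fa\to\RR^k\oplus V^*,\qquad
\Lambda_0h=\big(df(x_0)h,\ \Hess(t_0\cdot f)(x_0)(h,\cdot)|_V\big)
\]
has rank $q:=k-e+p$. Choose a subspace $Y\subset\fa$ of dimension $q$ on which
$\Lambda_0$ is injective. Rotate the coordinates $x=(y,z)$ so that
$Y=\{z=0\}$.

\medskip\noindent
\emph{Step 3: the stationary points lie near Lipschitz graphs.}
In this step the constants do not depend on $\eta$. Let $\Pi$ be the orthogonal
projection of covectors onto the $e'$-dimensional space
$\{\beta\in N_{x_0}^*:\beta|_{\fa'}=0\}$. Divide this space into cubes $\iota$
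of side $\rho$, and put
\[
\mathcal Z_\iota=\{(x,\tau'):\ (\tau,\tau')\in\mathcal R,\ x\in Z_{\tau\tau'},\
\Pi\,d\Psi_{\tau\tau'}(x)\in\iota\}.
\]
Only $\mathcal O(\rho^{-e'})$ of these sets are nonempty. Let $(x,\tau')$ and
$(\tilde x,\tau'')$ lie in the same $\mathcal Z_\iota$, and put
$h=\tilde x-x=(h_y,h_z)$. We claim that, for $\eta$ small,
\begin{equation}
\label{eq:cone}
|\xi_{\tau'}-\xi_{\tau''}|\le CT(|h|+\rho),\qquad |h_y|\le C(|h_z|+\rho).
\end{equation}

Put $\zeta=d\Psi_{\tau\tau'}(x)$ and $\tilde\zeta=d\Psi_{\tau\tau''}(\tilde x)$.
We compute their difference in two ways. First, by Taylor's formula,
\begin{equation}
\label{eq:one}
\tilde\zeta-\zeta=Hh+\omega+\mathcal O(\eta|h|),
\end{equation}
where
\[
H=\partial^2\Psi_{\tau\tau'}(x),\qquad
\omega=T^{-1}d(\varphi_{\tau'}-\varphi_{\tau''})(\tilde x).
\]
The Christoffel symbols are $\mathcal O(\eta)$ on $U$. So Lemma~\ref{l:phase}
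gives
\begin{equation}
\label{eq:facts}
\begin{gathered}
H=\mathcal O(1),\qquad H|_{\fa\times\fa'}=\mathcal O(\eta),\\
\omega|_{\fa'}=\mathcal O(\eta|\omega|),\qquad
|\xi_{\tau'}-\xi_{\tau''}|\le CT|\omega| .
\end{gathered}
\end{equation}

Second, the definition of the sets $Z_{\tau\tau'}$ shows that
$\zeta=t\cdot df(x)+\mathcal O(\rho)$ and
$\tilde\zeta=\tilde t\cdot df(\tilde x)+\mathcal O(\rho)$, with
$t,\tilde t=t_0+\mathcal O(\eta)$. Put
$\beta=(\tilde t-t)\cdot df(x_0)\in N_{x_0}^*$ and
$H_0=\Hess(t_0\cdot f)(x_0)$. Then
\begin{equation}
\label{eq:two}
\tilde\zeta-\zeta=H_0h+\beta+\mathcal O(\eta|h|+\eta|\beta|+\rho).
\end{equation}

Comparing \eqref{eq:one} with \eqref{eq:two}, we get
$|\omega|\le C(|\beta|+|h|+\rho)$. Comparing their restrictions to $\fa'$, we
then get $\beta|_{\fa'}=\mathcal O(|h|+\rho+\eta|\beta|)$. Since
$\Pi(\tilde\zeta-\zeta)=\mathcal O(\rho)$, \eqref{eq:two} gives the same bound
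for $\Pi\beta$. The map $\beta\mapsto(\beta|_{\fa'},\Pi\beta)$ is injective on
$N_{x_0}^*$. Hence, for small $\eta$,
\[
|\beta|+|\omega|\le C(|h|+\rho).
\]
This proves the first half of \eqref{eq:cone}.

Now restrict \eqref{eq:one} and \eqref{eq:two} to $V$, where $\beta$ vanishes.
Also use $f(x)=f(\tilde x)$, which gives $df(x_0)h=\mathcal O(\eta|h|)$. We find
\[
\Lambda h:=\big(df(x_0)h,\ (H_0-H)(h,\cdot)|_V\big)=\mathcal O(\eta|h|+\rho).
\]
By \eqref{eq:facts}, the linear map $\Lambda$ is bounded and equals
$\Lambda_0+\mathcal O(\eta)$ on $Y$. Thus
$|h_y|\le C(|h_z|+\eta|h|+\rho)$, and the second half of \eqref{eq:cone}
follows.

Let $Z_\iota\subset N_s$ be the projection of $\mathcal Z_\iota$. Taking $h=0$
in \eqref{eq:cone}, we see that each $x\in Z_\iota$ is paired with
$\mathcal O(T^{n\epsilon})$ cubes $\tau'$. Therefore
\begin{equation}
\label{eq:mult}
\sum_{\tau'}\mathbf 1_{Z_{\tau\tau'}}\le CT^{n\epsilon}\sum_\iota\mathbf 1_{Z_\iota}.
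\end{equation}
For nonempty $Z_\iota$, define $\gamma=(\gamma_1,\dots,\gamma_q)$ by
\[
\gamma_l(z)=\inf\{y'_l+C|z-z'|:\ (y',z')\in Z_\iota\},
\]
with $C$ as in \eqref{eq:cone}. Then $\gamma$ is $A$-Lipschitz, with $A$
independent of $\eta$, and \eqref{eq:cone} gives
\begin{equation}
\label{eq:graph}
Z_\iota\subset\{|y-\gamma(z)|\le A\rho\}.
\end{equation}

\medskip\noindent
\emph{Step 4: the mass near the graphs.}
Let $\eta_0$ be given by Lemma~\ref{l:trace} for this $A$. Since
$Y\subset\fa$, \eqref{eq:slow} allows us to fix $\eta$ so small that $v$
satisfies \eqref{eq:speed}. By the Sobolev inequality at scale $\ell$,
\[
|v_\tau(x)|^2\le C\ell^{-n}\sum_{|\alpha|\le n}\int_{|x'-x|\le\ell}
|v_{\tau,\alpha}(x')|^2\,dx',\qquad
v_{\tau,\alpha}:=e^{i\varphi_\tau}(\ell\partial)^\alpha w_\tau .
\]
For $\xi\in\tau$, the functions $\ell(\varphi_\xi-\varphi_\tau)$ are bounded in
$C^\infty$. Hence $v_{\tau,\alpha}$ is a wave sum with the same frequencies as
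$v_\tau$, and the $C^{3n}$ norms of its amplitudes are at most
$C\|a_\xi\|_{C^{4n}}$.

We integrate over $x\in Z_\iota$. A ball of radius $\ell$ meets $N_s$ in measure
$\mathcal O(\ell^{n-k})$. By \eqref{eq:graph}, $W_\ell\ge cT^{-2n\epsilon}$ on
the $\ell$-neighbourhood of $Z_\iota$. Lemma~\ref{l:trace} now gives
\[
\int_{Z_\iota}|v_\tau|^2\,dS\le CT^{2n\epsilon}\ell^{-k}\sum_{|\alpha|\le n}
\int W_\ell\,|v_{\tau,\alpha}|^2\,dx
\le CT^{2n\epsilon}\ell^{\,q-k-1/4}\,\tn{v_\tau}^2 .
\]
There are $\mathcal O(\ell^{-e'})$ values of $\iota$, and
$q-k-e'=p-e-e'\ge1$. By \eqref{eq:mult}, the left side of \eqref{eq:goal} is at
most
\[
CT^{3n\epsilon}\ell^{3/4}\,\tn{v_\tau}^2\le CT^{1/8-3/8}\,\tn{v_\tau}^2 .
\]
This is \eqref{eq:goal}.
\end{proof}

\section{Quantum unique ergodicity for restrictions}
\label{qer}

\begin{proof}[Proof of Theorem~\ref{t:loc}]
Write $u$ as a wave sum using Lemma~\ref{l:sum}. Then
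$F=F_*+\sum_{T\ge T_0}F_T$, where $F_*$ involves only pairs with
$|\xi-\xi'|\le CT_0$. Take the components of $f$ as part of a coordinate system
on $U$, and differentiate under the integral sign. Each frequency belongs to
$\mathcal O(T^n)$ pairs in $\mathcal P_T$, so \eqref{eq:lip} gives
\[
\|F_*\|_{C^1}\le C\tn u^2,\qquad\|F_T\|_{C^1}\le CT^{n+1}\tn u^2 .
\]
Interpolating with Proposition~\ref{p:dec},
\[
\|F_T\|_{C^\kappa}\le CT^{-(1-\kappa)/4+\kappa(n+1)}\tn u^2=CT^{-1/8}\tn u^2 .
\]
This is summable over dyadic $T$.
\end{proof}

For the sign changes and the lower bound we need two geometric consequences of
admissibility. We write $\nu_i$ for the component of a covector $\nu$ in the
$i$th factor.

\begin{lem}
\label{l:geo}
Let $N$ be admissible and nonempty.

\emph{(i)} For each $\omega\in[0,\infty)^r\setminus0$, the set of $x\in N$ at
which some $\nu\in N_x^*$ has $|\nu_i|=\omega_i$ for all $i$ is closed and has
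measure zero in $N$.

\emph{(ii)} Some flat plane at some point of $N$ is transversal to $N$.
\end{lem}

\begin{proof}
(i) Closedness is clear. Let $(x,\nu)$ be such a point of the conormal bundle.
Choose unit vectors $g_i$ spanning a flat plane $\fa$, with $g_i$ dual to a
multiple of $\nu_i$ when $\omega_i>0$. Extend each $g_i$ to a vector field
tangent to the $i$th factor. On the conormal bundle near $(x,\nu)$, define
\[
G_i(\zeta)=|\zeta_i|-\omega_i\ \text{ if }\omega_i>0,\qquad
G_i(\zeta)=\zeta(g_i)\ \text{ if }\omega_i=0 .
\]
The points in question lie in $G^{-1}(0)$. At $(x,\nu)$, the differential of $G$
is, up to signs, the covariant derivative of $\zeta$ restricted to $\fa$.
Variations in the fibre contribute a space of dimension $k-e(\fa)$, whose
elements vanish on $\fa\cap T_xN$. Variations of the base point, restricted to
$\fa\cap T_xN$, are given by $\II_\nu$. By \eqref{eq:adm} with $\fa'=\fa$, the
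rank of $dG$ exceeds $k$. The conormal bundle has dimension $n$, so
$G^{-1}(0)$ lies locally in a submanifold of dimension $n-k-1<\dim N$. Its
projection to $N$ has measure zero.

(ii) Choose $(x,\fa)$ minimizing $e(\fa)$, and suppose that $e(\fa)>0$. By
semicontinuity, $e$ is constant near $(x,\fa)$. So there is a smooth nonzero
conormal $\nu$, defined for nearby points and planes, which annihilates the
plane. Move $x$ along $N$ with velocity $h$, and move $\fa$ by parallel
transport, which preserves flat planes. Differentiating $\nu|_\fa=0$ gives
$\II_\nu(h,g)=0$ for all $g\in\fa\cap T_xN$. This contradicts \eqref{eq:adm}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:que}]
Regard the $u_j$ as functions on $X$. They are bounded in $L^2$ on every ball.
Fix $x_0\in N$, take $f$, $U$, $\psi$ as in Theorem~\ref{t:loc}, and let $F_j$ be
the function associated with $u_j$. For $\chi\in C_{\rm c}(\RR^k)$, apply
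\eqref{eq:que} to the periodization of $\psi\cdot(\chi\circ f)$. This shows that
$F_j$ converges weakly to the smooth function
\[
s\longmapsto\frac1{\vol(M)}\int\delta(f-s)\,\psi\,d\vol .
\]
By \eqref{eq:holder}, the $F_j$ are bounded and equicontinuous. So the
convergence is uniform, and in particular it holds at $s=0$. The measure
$\delta(f)\,d\vol$ is a smooth positive multiple of $dS$. A partition of unity
now gives \eqref{eq:quer} for smooth $\psi$. The case of continuous $\psi$
follows, because the restrictions are bounded in $L^2_{\rm loc}(N)$.

Suppose next that, along a subsequence, $u_j$ is real and does not change sign
on a nonempty open set $N'\subset N$. Let $\lambda^{(j)}$ be the parameter of
$u_j$ from Lemma~\ref{l:sum}. Then $|\lambda^{(j)}|\to\infty$, and we may assume
that $\lambda^{(j)}/|\lambda^{(j)}|\to\omega$. Choose a nonzero function
$0\le\psi\in C_{\rm c}^\infty(N')$ supported away from the set in
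Lemma~\ref{l:geo}(i). The $i$th component of $d\varphi_\xi$ has length
$\lambda_i^{(j)}$. Hence $|d\varphi_\xi|_{TN}|\ge c|\lambda^{(j)}|$ on
$\supp\psi$, for all $\xi$ and all large $j$. The wave sum has
$\mathcal O(|\lambda^{(j)}|^n)$ terms, so
$|u_j|\le C|\lambda^{(j)}|^{n/2}$ on $\supp\psi$. Integrating by parts $J$ times
in each term, we get
\[
\int_N\psi\,|u_j|^2\,dS\le C|\lambda^{(j)}|^{n/2}\Big|\int_N\psi\,u_j\,dS\Big|
\le C|\lambda^{(j)}|^{n-J}\longrightarrow0 .
\]
This contradicts \eqref{eq:quer}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:prod}]
The upper bound follows from Theorem~\ref{t:loc}. For the lower bound we use
the following result of~\cite{d-j}. Let $M_i$ be a compact connected hyperbolic
surface, and let $a\in C_{\rm c}^\infty(T^*M_i)$ not vanish identically on
$S^*M_i$. Then $\|w\|\le C\|\Op_h(a)w\|$ for all small $h$ and all solutions of
$-h^2\Delta w=w$.

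Suppose that $u_j$ are normalized joint eigenfunctions on $M=\prod M_i$ with
$\min_iE_i\to\infty$ and $\|u_j\|_{L^2(N)}\to0$. Put $h_i=E_i^{-1/2}$, and use a
positive quantization on each factor. Along a subsequence,
\[
\big\langle(\Op_{h_1}(a_1)\otimes\dots\otimes\Op_{h_r}(a_r))u_j,u_j\big\rangle
\longrightarrow\int a_1\otimes\dots\otimes a_r\,d\mu ,
\]
where $\mu$ is a probability measure on $\prod S^*M_i$. Its image under the
projection $\pi$ to $M$ is the weak limit of $|u_j|^2d\vol$. By Egorov's theorem
in each factor, $\mu$ is invariant under the product $\Phi_y$, $y\in\RR^r$, of
the geodesic flows. A joint eigenspace is a tensor product of eigenspaces, so
the quoted inequality can be applied in each factor in turn. Hence $\mu$ has
full support.

By Lemma~\ref{l:geo}(ii), there is a point $w_0\in\prod S^*M_i$ over some
$x_0\in N$ such that $y\mapsto f(\pi\Phi_yw_0)$ is a submersion at $0$. Take
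$\psi\ge0$ as in Theorem~\ref{t:loc}, with $\psi(x_0)>0$. Take
$0\le\chi\in C_{\rm c}^\infty(\RR^r)$ with small support, $\chi(0)>0$ and
$\int\chi=1$. If $\mathcal V$ is a small neighbourhood of $w_0$, then
$\mu(\mathcal V)>0$, and invariance gives
\[
\mu\ge\int\chi(y)\,(\Phi_y)_*(\mu|_{\mathcal V})\,dy .
\]
By the submersion property, $f_*(\psi\,\pi_*\mu)\ge c\,ds$ near $s=0$, for some
$c>0$. This measure is the weak limit of $F_j(s)\,ds$. The $F_j$ are
equicontinuous, so $\liminf F_j(0)\ge c$. This contradicts
$\|u_j\|_{L^2(N)}\to0$.
\end{proof}

\appendix

\section{Generic submanifolds are admissible}
\label{s:a}

\begin{prop}
Assume \eqref{eq:range}, and let $N$ be a compact manifold of dimension $n-k$,
possibly with boundary. The admissible embeddings are open and dense among all
smooth embeddings of $N$ in $X$. The same holds for embeddings in a manifold
$\Gamma\backslash X$.
\end{prop}

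\begin{proof}
In normal coordinates at $x$, the $2$-jet of a defining map is a pair $(D,Q)$.
Here $D:\RR^n\to\RR^k$ is linear and $Q$ is an $\RR^k$-valued symmetric bilinear
form. Let $t\in\mathbb S^{k-1}$, and let the flat planes $\fa$, $\fa'$ be spanned
by unit vectors $g_i$, $g_i'$. Consider the square matrix of size $r+k$
\[
\mathcal M=\begin{pmatrix}\big(t\cdot Q(g_i,g_j')\big)_{ij}&(Dg_1,\dots,Dg_r)^{\mathsf T}\\[2pt]
(Dg_1',\dots,Dg_r')&0\end{pmatrix}.
\]
If $D$ is onto, row and column operations give
\[
\rank\mathcal M=(k-e(\fa))+(k-e(\fa'))+p,
\]
where $p$ is the rank in \eqref{eq:adm}. Thus \eqref{eq:adm} says that
$\rank\mathcal M>2k$. Since $(t,\fa,\fa')$ ranges over a compact set,
admissibility is an open condition.

For density, put $m=r-k$ and fix $(t,\fa,\fa')$. As $(D,Q)$ varies,
$\mathcal M$ fills a linear space $\mathcal L$. Choose signs so that
$g_i'\ne-g_i$. Then there are covectors $l_i$ on the $i$th factor with
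$l_i(g_i)=l_i(g_i')=1$. Building $D$ and $Q$ from the $l_i$, we see that
$\mathcal L$ contains the space $\mathcal L_0$ of all matrices
\[
\begin{pmatrix}S&R^{\mathsf T}\\R&0\end{pmatrix},\qquad S=S^{\mathsf T}.
\]

We count dimensions over $\mathbb C$. The $k\times r$ matrices $R$ of rank $k-e$
have codimension $e(m+e)$. For such $R$, the inequality
$\rank\mathcal M\le2k$ means that $S$ has rank at most $2e$ on the
$(m+e)$-dimensional kernel of $R$. If $e<m$, this has codimension
$\frac12(m-e)(m-e+1)$ in $S$, and
\[
e(m+e)+\tfrac12(m-e)(m-e+1)=\tfrac12m(m+1)+e^2+\tfrac12e(e-1).
\]
If $e\ge m$, then already $e(m+e)\ge\frac12m(m+1)$. So the variety
$\{\rank\mathcal M\le2k\}$ has codimension at least $\frac12m(m+1)$ in
$\mathcal L_0$.

The same bound holds in $\mathcal L$. Indeed, every irreducible component of the
variety is a cone and so meets $\mathcal L_0$, and by the affine dimension
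theorem its codimension cannot increase on intersecting with $\mathcal L_0$. The
bound passes to real points, and then to the linear space of pairs $(D,Q)$.

Now let $(t,\fa,\fa')$ vary. It has $k-1+2(n-r)$ parameters. The inadmissible
pairs $(D,Q)$ therefore form a semialgebraic set of codimension at least
\[
\tfrac12m(m+1)-(k-1)-2(n-r)\ \ge\ n-k+1,
\]
where we used \eqref{eq:range}. This set depends only on the $2$-jet of the
submanifold, and it is invariant under isometries fixing $x$. The $2$-jets of
defining submersions, and the $2$-jets of immersions, both map submersively
onto the $2$-jets of submanifolds. So the inadmissible $2$-jets of immersions of
$N$ form a countable union of submanifolds of codimension greater than $\dim N$.
By Thom's transversality theorem, a dense set of embeddings avoids them.
\end{proof}

\section{Failure of the local bound beyond the rank}
\label{s:b}

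Let $N$ be any submanifold of codimension $k$ through the origin $x_0$. Fix
$b^0\in\BB$. For large $\Lambda$, put $\lambda=(\Lambda,\dots,\Lambda)$ and
consider the joint eigenfunction
\[
u=\Lambda^{3(n-r)/4}\int_{|b-b^0|\le\Lambda^{-1/2}}e_{\lambda,b}\,db ,
\]
which is a beam along one flat. Splitting the integral as in the proof of
Lemma~\ref{l:sum}, we get a wave sum with $\mathcal O(\Lambda^{(n-r)/2})$ terms.
Its amplitudes are $\mathcal O(\Lambda^{-(n-r)/4})$ in $C^J(B(x_0,3))$. The
estimates \eqref{eq:lip} hold on this ball as well. Integration by parts and
Schur's test then give $\|u\|_{L^2(B(x_0,2))}\le C$.

On a ball of radius $c\Lambda^{-1/2}$ about $x_0$, with $c$ small, the phase of
the integrand varies by less than $1$ as $b$ varies. Hence
$|u|\ge c\Lambda^{(n-r)/4}$ on that ball, and
\[
\int_{N\cap B(x_0,c\Lambda^{-1/2})}|u|^2\,dS\ \ge\
c\,\Lambda^{(n-r)/2}\Lambda^{-(n-k)/2}=c\,\Lambda^{(k-r)/2}.
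\]
This is unbounded if $k>r$. For a product of hyperbolic planes, $k>r$ means
$\dim N<n/2$. These beams are not automorphic, so \eqref{eq:quer} may still be
true in that range, but it cannot follow from a local bound such as
\eqref{eq:holder}.

\end{document}
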